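\documentclass[11pt]{article}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathcal{E}}

\title{\normalsize\bf RESTRICTION OF EIGENFUNCTIONS TO ARBITRARY SMOOTH OR CONVEX SURFACES ON THE 3-DIMENSIONAL TORUS}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $F$ be an $L^2$-normalised Laplace eigenfunction of frequency $\lambda$ on the three-dimensional torus. We show that its $L^2$ norm on any compact $C^{1,1}$ surface is $O(\lambda^\epsilon)$, with no hypothesis on the curvature. This is the exponent predicted by Bourgain and Rudnick. The same bound holds, uniformly, on the boundaries of all convex bodies of diameter at most one. The proof reduces the problem to counting lattice points of a sphere inside a tube, and the count rests on Vojta's height inequality. Without that input we obtain the exponent $2/9$.
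\end{abstract}
{\bf Keywords:} toral eigenfunctions, restriction estimates, lattice points on spheres, heights.
\\
{\bf MSC(2020):} 35P20, 11P21, 11G50.

\section{Introduction}
\subsection{Restriction to surfaces and lattice points on spheres}
Let $\T^3=\R^3/\Z^3$ and $e(t)=e^{2\pi it}$. A non-constant solution of $(\Delta+\lambda^2)F=0$ on $\T^3$ has $\lambda=2\pi R$, where $R^2=m$ is a positive integer, and is of the form
\begin{equation*}
F(x)=F_a(x)=\sum_{\mu\in\E}a_\mu e(\langle\mu,x\rangle),
\qquad \E:=\{\mu\in\Z^3:|\mu|^2=m\}.
\end{equation*}
Its norm $\|F\|_2$ in $L^2(\T^3)$ equals the $\ell^2$ norm $\|a\|$. Given a surface $\Sigma$, we ask how large $\|F\|_{L^2(\Sigma)}$ can be.

On any closed manifold, the restriction of an eigenfunction to a smooth hypersurface satisfies
\begin{equation}
\label{general}
\|F\|_{L^2(\Sigma)}\ll\lambda^{1/4}\|F\|_2,
\end{equation}
and this is sharp on the round sphere (Tataru \cite{tataru}, Burq, G\'erard and Tzvetkov \cite{bgt}). Bourgain and Rudnick \cite[Conjecture 1.9]{br} conjectured that on $\T^d$ the factor $\lambda^{1/4}$ can be dropped for every real analytic hypersurface. For $d=2$ the divisor bound gives $\lambda^\epsilon$ at once. For $d=3$ there are typically $\lambda^{1+o(1)}$ lattice points, and the exponent itself is in question.

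Two classes of surfaces are well understood. For nowhere vanishing curvature, the conjecture was proved in \cite{br} when $d\le3$, by Demeter \cite{demeter} for the paraboloid in $\T^4$, and by Gao, Zhang and Zhang \cite{gzz} in all dimensions. For pieces of hyperplanes, \cite{gzz} proves it up to a power of $\log\lambda$, following work of Huang and Zhang \cite{hz} and Zhang and Zhu \cite{zz}. The case of a general smooth hypersurface is raised in \cite[Section 1]{gzz}. Neither class contains, for instance, a piece of a circular cylinder with irrational axis, or a surface whose Gauss curvature changes sign. We determine the exponent for all smooth surfaces in $\T^3$.

{\em Notation.} We write $f\ll g$ or $f=O(g)$ for $|f|\le Cg$. Implied constants may depend on $\epsilon$, $\eta$, the surface and the parameter $A$ below, but never on $m$ or the coefficients $a$. The estimates are trivial for bounded $m$, so we take $m$ large and $\E$ non-empty.

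\subsection{Vojta's inequality}
Our main arithmetic input is the following statement, in which $h$ denotes a logarithmic Weil height.
\begin{thm}[Vojta's inequality, empty boundary]
\label{vojta}
Let $X$ be a smooth projective variety over $\Q$, with canonical divisor $K_X$ and an ample divisor $L$. For every $\epsilon>0$ there is a proper Zariski closed set $Z\subset X$ such that
\begin{equation*}
h_{K_X}(P)\le\epsilon h_L(P)+O(1)\qquad\text{for all }P\in X(\Q)\setminus Z.
\end{equation*}
\end{thm}
This was conjectured by Vojta \cite{vojta}, and a proof has been given by OpenAI \cite{openai}. The same case is used in \cite{twotorus} to obtain uniform $L^p$ bounds on $\T^2$. The proof is a recent preprint, and we use the statement as a black box. A reader who prefers to regard it as a conjecture should read Theorems \ref{main} and \ref{convex} as conditional on it.

\subsection{Statements of the main results}
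\begin{thm}
\label{main}
Let $\Sigma$ be a compact subset of an embedded $C^{1,1}$ surface in $\T^3$. Then for all $\epsilon>0$ and all eigenfunctions $F$ of frequency $\lambda>0$,
\begin{equation*}
\|F\|_{L^2(\Sigma)}\ll\lambda^\epsilon\|F\|_2.
\end{equation*}
\end{thm}
The exponent is optimal, since a plane wave has constant modulus. For convex surfaces no regularity is needed, and the constant does not depend on the surface.
\begin{thm}
\label{convex}
For every $\epsilon>0$ there is $C_\epsilon$ such that, for every convex body $B\subset\R^3$ of diameter at most $1$ and every eigenfunction $F$ of frequency $\lambda>0$,
\begin{equation*}
\|F\|_{L^2(\partial B)}\le C_\epsilon\lambda^\epsilon\|F\|_2.
\end{equation*}
\end{thm}
\noindent
Theorems \ref{main} and \ref{convex} are proved in Section \ref{sectubes}. Classical tools alone still give an improvement on \eqref{general}.
\begin{thm}
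\label{classical}
Independently of Theorem \ref{vojta}, the estimates of Theorems \ref{main} and \ref{convex} hold with $\lambda^{2/9+\epsilon}$ in place of $\lambda^\epsilon$.
\end{thm}
\noindent
Theorem \ref{classical} is proved in Section \ref{secslice}.

We do not remove the factor $\lambda^\epsilon$, as the full conjecture of Bourgain and Rudnick would require for analytic surfaces, and we do not treat $d\ge4$.

\subsection{Outline of the paper}
In Section \ref{secreduce} we bound the restriction norm by the number of points of $\E$ in certain tubes. Frequencies of spread $K$ cannot distinguish $\Sigma$ from a plane at distance $1/K$. Where $\Sigma$ is this close to a plane over a large square, orthogonality reduces $K$. The remaining part of $\Sigma$ has small area, and there we count lattice points.

In Section \ref{secslice} we count by slicing the tube with rational planes. The sharp count takes three steps. In Section \ref{secheights} we deduce from Theorem \ref{vojta} that the rational points of a variety at which the tangent space has large height lie on a hypersurface of bounded degree. In Section \ref{seccurves} we show that a curve of bounded degree contains $O(R^\epsilon)$ points of $\E$. In Section \ref{sectubes} we cover the lattice points of a tube by the expected number of such curves. Two routine lemmas are left to Section \ref{secaux}.

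\section{A bound in terms of lattice points in tubes}
\label{secreduce}
\subsection{Definitions and notation}
\begin{defin}
Let $\psi:\R^2\to\R$ be continuous. For a dyadic square $Q$, let $3Q$ be the concentric square of triple side, and put
\begin{equation*}
\beta(Q):=\min_{P\text{ affine}}\ \sup_{3Q}|\psi-P|.
\end{equation*}
Denote a minimiser by $P_Q$. Given $A\ge1$, we call $\psi$ {\bf $A$-admissible} if it is $A$-Lipschitz and
\begin{equation}
\label{adm}
\sum_{Q\subset U\text{ of side }s}\beta(Q)\le A
\end{equation}
for every dyadic square $U$ of side $1$ and every dyadic $s\le1$. An {\bf $A$-patch} is, up to a permutation of the coordinates, the graph of such a function over such a square $U$.
\end{defin}
If $Q$ has side $s$, the Lipschitz condition gives
\begin{equation}
\label{lip}
\beta(Q)\le3As,\qquad|\nabla P_Q|\le3A.
\end{equation}
The next lemma is proved in Section \ref{secaux}.
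\begin{lemma}
\label{patches}
The surface of Theorem \ref{main} is covered by finitely many $A$-patches, for some $A$. The boundary of a convex body of diameter at most $1$ is covered by $24$ patches with $A=72$.
\end{lemma}
The area element of an $A$-patch is at most $2A\,dy$, and $\E$ is invariant under permutations of the coordinates. It therefore suffices to estimate $\int_U|F(y,\psi(y))|^2dy$ with a constant depending on $\psi$ only through $A$.

\begin{defin}
For $u\in\R^2$ with $|u|\le3A$, let $\pi_u(\xi):=(\xi_1,\xi_2)+\xi_3u$. A {\bf tube} of length $K$ and width $k$ is a set
\begin{equation*}
\{\xi\in\R^3:\ |\pi_u(\xi)-\zeta|_\infty\le k,\ \ |\xi_3-z|\le K\},\qquad\zeta\in\R^2,\ z\in\R.
\end{equation*}
We let $\nu(K,k)$ be the largest number of points of $\E$ in such a tube.
\end{defin}

\begin{prop}
\label{reduction}
Fix $0<\eta<1/3$, and let $\mathcal M$ be the supremum of
\begin{equation*}
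\min\left(1,\frac K{k^2}\right)\nu(K,k)
\end{equation*}
over the range
\begin{equation}
\label{range}
1\le k\le K\le2R,\qquad K^2\le kR^{1+3\eta}.
\end{equation}
Then for every $A$-admissible $\psi$ and every dyadic unit square $U$,
\begin{equation*}
\int_U|F_a(y,\psi(y))|^2dy\ll\mathcal M\log R\cdot\|a\|^2.
\end{equation*}
\end{prop}
The proof is an induction on scales. It uses two standard devices: a Taylor expansion to pass between nearby surfaces, and orthogonality on a plane.

\subsection{Preparatory results}
In the next two lemmas $a$ is supported in an axis-parallel cube of side $K$, whose centre has third coordinate $z$.
\begin{lemma}
\label{taylor}
Put $a^{(n)}_\mu:=a_\mu((\mu_3-z)/K)^n$, so that $\|a^{(n)}\|\le\|a\|$. If $|t-t'|\le1/K$, then
\begin{equation*}
|F_a(y,t)|^2\le e^{2\pi}\sum_{n\ge0}\frac{(2\pi)^n}{n!}|F_{a^{(n)}}(y,t')|^2.
\end{equation*}
\end{lemma}
\begin{proof}
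Apply Cauchy--Schwarz to the identity
\begin{equation*}
F_a(y,t)=e(z(t-t'))\sum_{n\ge0}\frac{(2\pi iK(t-t'))^n}{n!}F_{a^{(n)}}(y,t').\qedhere
\end{equation*}
\end{proof}

\begin{lemma}
\label{plane}
Let $Q$ be a square of side $s\le1$, and $P$ an affine function with gradient $u$, $|u|\le3A$. Then
\begin{equation}
\label{planea}
\int_Q|F_a(y,P(y))|^2dy\ll s^2\nu(K,1/s)\|a\|^2.
\end{equation}
Suppose moreover that $2K_1^2s\ge R^{1+\eta}$, and write $a=\sum_\sigma a_\sigma$ according to a grid of cubes $\sigma$ of side $K_1$. Then
\begin{equation}
\label{planeb}
\int_Q|F_a(y,P(y))|^2dy\ll\sum_\sigma\int_{3Q}|F_{a_\sigma}(y,P(y))|^2dy+s^2\|a\|^2.
\end{equation}
\end{lemma}
\begin{proof}
The frequencies of $F_a(y,P(y))$ are the points $\pi_u(\mu)$. Let $0\le w\le1$ be a rescaled smooth bump, equal to $1$ on $Q$ and supported in $3Q$. Inserting $w$ and expanding the square, we bound the integral in \eqref{planea} by a constant times
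\begin{equation*}
s^2\sum_{\mu,\mu'}|a_\mu||a_{\mu'}|\,(1+s|\pi_u(\mu-\mu')|)^{-3}.
\end{equation*}
At most $\nu(K,1/s)$ points in the support of $a$ project into any axis-parallel square of side $1/s$. Schur's test now gives \eqref{planea}.

For \eqref{planeb}, put $k=R^\eta/s$ and $g_\sigma(y)=w(y)F_{a_\sigma}(y,P(y))$. Let $\Omega_\sigma$ be the $k$-neighbourhood of $\pi_u(\E\cap\sigma)$. By the rapid decay of $\widehat w$, and since $\#\E\ll R^2$,
\begin{equation*}
\sum_\sigma\|\widehat g_\sigma\|_{L^2(\R^2\setminus\Omega_\sigma)}\ll sR^{-1}\sum_\mu|a_\mu|\ll s\|a\|.
\end{equation*}
By Plancherel's theorem, it remains to show that each $\zeta\in\R^2$ belongs to $O(1)$ of the sets $\Omega_\sigma$.

We have $\sqrt{Rk}\le\sqrt2K_1$. If $k>R$, only $O(1)$ cubes meet $\E$, so assume $k\le R$. Write the line $\pi_u^{-1}(\zeta)$ as $\{p+tv:t\in\R\}$, with $|v|=1$ and $p\perp v$. If $\zeta\in\Omega_\sigma$, then $\sigma$ contains a point of $\E$ within distance $k$ of some $p+tv$, and hence
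\begin{equation*}
\big|t^2+|p|^2-R^2\big|\le3Rk.
\end{equation*}
This confines $|t|$ to an interval of length $\sqrt{6Rk}$. Thus $\sigma$ meets one of two balls of radius $O(K_1)$ determined by $\zeta$, which leaves $O(1)$ cubes.
\end{proof}

\subsection{Proof of Proposition \ref{reduction}}
\begin{proof}
Let $D(K)$ be the least constant such that
\begin{equation*}
\int_U|F_a(y,\psi(y))|^2dy\le D(K)\|a\|^2
\end{equation*}
for all dyadic unit squares $U$ and all $a$ supported in an axis-parallel cube of side $K$. We must bound $D(2R)$.

Let $1\le K\le2R$, and let $\ell$ be the largest dyadic number not exceeding $\min(1,R^{1+3\eta}K^{-2})$. Call a dyadic square $Q$ {\em flat} if $\beta(Q)\le1/K$. By \eqref{lip}, all sufficiently small squares are flat. Partition $U$ into the maximal flat dyadic squares of side at most $\ell$. By Lemma \ref{taylor} and \eqref{planea}, a flat square of side $s$ satisfies
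\begin{equation}
\label{onesquare}
\int_Q|F_a(y,\psi(y))|^2dy\ll s^2\nu(K,1/s)\|a\|^2.
\end{equation}

Consider first the squares of the partition with side $s<\ell$. Their parents are not flat. Hence $1/s\le6AK$ by \eqref{lip}, and by \eqref{adm} there are at most $\min(s^{-2},4AK)$ of them. With $k=1/s$, their total contribution is
\begin{equation*}
\ll\min(1,K/k^2)\,\nu(K,k)\|a\|^2\ll\mathcal M\|a\|^2.
\end{equation*}
Indeed, if $k\le K$ then $(K,k)$ satisfies \eqref{range}. If $K<k\le6AK$, then $\nu(K,k)\ll\nu(K,K)$ and $(K,K)$ satisfies \eqref{range}. Summing over $s$, these squares contribute $O(\mathcal M\log R\cdot\|a\|^2)$.

For the squares of side $\ell$ there are two cases.
\begin{itemize}
\item
If $K^2\le R^{1+3\eta}$, then $\ell=1$, and \eqref{onesquare} bounds the contribution by $O(\mathcal M\|a\|^2)$. Therefore
\begin{equation}
\label{base}
D(K)\ll\mathcal M\log R.
\end{equation}
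\item
If $K^2>R^{1+3\eta}$, put $K_1=KR^{-\eta}\ge1$, so that $2K_1^2\ell\ge R^{1+\eta}$. On each flat square $Q$ of side $\ell$, we pass from $\psi$ to $P_Q$ by Lemma \ref{taylor}, apply \eqref{planeb}, and return from $P_Q$ to $\psi$ on $3Q$ by Lemma \ref{taylor}. The integral over $Q$ is then
\begin{equation*}
\ll\sum_{n,n'\ge0}\frac{(2\pi)^{n+n'}}{n!\,n'!}\sum_\sigma\int_{3Q}\big|F_{a_\sigma^{(n+n')}}(y,\psi(y))\big|^2dy+\ell^2\|a\|^2.
\end{equation*}
The coefficients $a_\sigma^{(n+n')}$ do not depend on $Q$. The squares $3Q$ have bounded overlap and lie in $3U$, a union of nine unit squares. Summing over $Q$ and using $\sum_\sigma\|a_\sigma\|^2=\|a\|^2$, we obtain
\begin{equation}
\label{step}
D(K)\ll D(KR^{-\eta})+\mathcal M\log R.
\end{equation}
\end{itemize}
Starting at $K=2R$, we reach the range of \eqref{base} after $O(1/\eta)$ applications of \eqref{step}.
\end{proof}

\section{Slicing by planes: proof of Theorem \ref{classical}}
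\label{secslice}
Every plane contains $O(R^\epsilon)$ points of $\E$, uniformly in the plane \cite[(2.6)]{br}. Bourgain and Rudnick \cite[Lemma 2.3]{br} combined this with Diophantine approximation to count points in caps, and Maffucci \cite[Section 6]{maffucci} did so for spherical segments. The same slicing method applies to tubes.
\begin{lemma}
\label{slice}
For $1\le k\le K$ we have $\nu(K,k)\ll R^\epsilon(Kk^2)^{1/3}$.
\end{lemma}
\begin{proof}
Put $M=(K/k)^{1/3}$. By Minkowski's theorem on linear forms, there is a non-zero $b\in\Z^3$ with
\begin{equation*}
|b_1|,|b_2|\le M,\qquad|b_3-u_1b_1-u_2b_2|\le M^{-2}.
\end{equation*}
We have
\begin{equation*}
\langle b,\xi\rangle=\langle(b_1,b_2),\pi_u(\xi)\rangle+(b_3-u_1b_1-u_2b_2)\xi_3.
\end{equation*}
So $\langle b,\xi\rangle$ varies on the tube by at most $4Mk+2KM^{-2}=6(Kk^2)^{1/3}$. The lattice points of the tube therefore lie on $O((Kk^2)^{1/3})$ planes.
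\end{proof}

\begin{proof}[Proof of Theorem \ref{classical}]
Write $\theta=K/k^2$. In the range \eqref{range} we have $\theta\le R^{2+6\eta}K^{-3}$. By Lemma \ref{slice},
\begin{equation*}
\min(1,\theta)\,\nu(K,k)\ll R^\eta K^{2/3}\min(\theta^{-1/3},\theta^{2/3})\le R^\eta K^{2/3}\theta^{2/9}\le R^{4/9+3\eta}.
\end{equation*}
Now apply Proposition \ref{reduction} and Lemma \ref{patches}, and take square roots.
\end{proof}

\section{Heights of tangent spaces}
\label{secheights}
Let $v$ run over the places of $\Q$, with the usual absolute values. The height of $t\in\Q$ is $H(t)=\prod_v\max(1,|t|_v)$, and for $x\in\Q^n$ we put $H(x)=\max_jH(x_j)$. In this section a variety is geometrically irreducible, of positive dimension, and defined over $\Q$.
\begin{defin}
Let $x\in\Q^n$, and let $T\subset\Q^n$ be a subspace with Pl\"ucker coordinates $\tau_I$, where $I\subset\{1,\dots,n\}$ and $\#I=\dim T$. The {\bf height of $T$ at $x$} is
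\begin{equation}
\label{tanheight}
\mathcal H(x,T):=\prod_v\ \max_I\frac{|\tau_I|_v}{\prod_{j\in I}\max(1,|x_j|_v)^2}.
\end{equation}
\end{defin}
By the product formula, this does not depend on the scaling of $(\tau_I)$. Using one non-zero $\tau_I$ at all places gives
\begin{equation}
\label{trivial}
\mathcal H(x,T)\ge H(x)^{-2n}.
\end{equation}
We shall get better lower bounds by choosing different sets $I$ at different places.

\begin{lemma}
\label{fixed}
Let $V\subset\mathbb A^n$ be a variety. There is a proper closed subset $Z\subset V$, defined over $\Q$ and containing the singular locus, such that
\begin{equation*}
\mathcal H(x,T_xV)\ll_VH(x)\qquad\text{for all }x\in V(\Q)\setminus Z.
\end{equation*}
\end{lemma}
\begin{proof}
Let $r=\dim V$, and let $\phi:X\to(\mathbb P^1)^n$ be a resolution of singularities of the closure of $V$. Its differential gives a morphism of vector bundles
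\begin{equation*}
\textstyle\bigwedge^rd\phi:\ \bigwedge^rTX\longrightarrow\phi^*\bigwedge^rT(\mathbb P^1)^n.
\end{equation*}
The local factors in \eqref{tanheight} are the norms on the target which come from the standard metrics on $T\mathbb P^1=\mathcal O(2)$. Fix an adelic metric $\|\cdot\|_v$ on the line bundle $\bigwedge^rTX=\mathcal O(-K_X)$ (see \cite[Section 2.7]{bg}). Since $X$ is projective, the norm of $\bigwedge^rd\phi$ on $X(\Q_v)$ is bounded by a constant $c_v$. Spreading out over $\Z$, we may take $c_v=1$ for all but finitely many $v$.

Restrict to a smooth dense open subset of $V$ over which $\phi$ is an isomorphism. Let $P=\phi^{-1}(x)$, and let $\tau$ be a rational generator of $\bigwedge^rT_PX$. Then
\begin{equation*}
\log\mathcal H(x,T_xV)\le\sum_v\log\|\tau\|_v+O(1)=h_{K_X}(P)+O(1).
\end{equation*}
As $\phi^{-1}$ is a fixed rational map, $h_L(P)\ll1+\log H(x)$ for an ample $L$. The lemma follows from Theorem \ref{vojta} with $\epsilon$ small enough.
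\end{proof}

We need a version which is uniform in the variety. We obtain it by passing to fibre powers, a device of Caporaso, Harris and Mazur \cite{chm}, which is also combined with Theorem \ref{vojta} in \cite{twotorus}.
\begin{prop}
\label{uniform}
Given $n,d\ge1$ and $\epsilon>0$, there is $D$ with the following property. Let $Y\subset\mathbb A^n$ be a variety of degree at most $d$, let $H\ge D$, and let $S$ be a set of smooth rational points of $Y$ satisfying
\begin{equation*}
H(x)\le H,\qquad\mathcal H(x,T_xY)\ge H^\epsilon.
\end{equation*}
Then some polynomial of degree at most $D$ vanishes on $S$ but not on $Y$.
\end{prop}
\begin{proof}
Suppose that $(Y_j,H_j,S_j)$ is a counterexample with $D=j$, for each $j\ge1$. Fix a non-principal ultrafilter on $\mathbb N$, and say ``most $j$'' for a set of indices belonging to it. Most $Y_j$ have the same dimension $r$.

The subvarieties of $\mathbb A^n$ of dimension $r$ and degree at most $d$ belong to finitely many algebraic families. Let $c$ be the largest dimension of their parameter spaces. For every $t$, all the powers $Y^t$ then lie in one closed subset of $\mathbb A^{nt}$, defined over $\Q$, of dimension at most $rt+c$. Choose $t$ so that
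\begin{equation}
\label{chooset}
\epsilon(t-c)-2nc\ge2.
\end{equation}

The rational polynomials which vanish on $Y_j^t$ for most $j$ form a prime ideal, since each $Y_j^t$ is irreducible. Let $V$ be its zero set. Then $\dim V\le rt+c$, and $Y_j^t\subset V$ for most $j$, because the ideal is finitely generated.

A polynomial of degree at most $j$ which vanishes on $S_j$ vanishes on $Y_j$. Applying this to one factor at a time, a polynomial of degree at most $j$ which vanishes on $S_j^t$ vanishes on $Y_j^t$. Hence, if $Z\subset V$ is any proper closed subset defined over $\Q$, then $S_j^t\not\subset Z$ for most $j$. In particular $V(\Q)$ is dense in $V$, so $V$ is geometrically irreducible. By Lemma \ref{fixed}, for most $j$ there is $x=(x^1,\dots,x^t)\in S_j^t$, smooth on $V$, such that $T:=T_xV$ satisfies
\begin{equation}
\label{upper}
\mathcal H(x,T)\ll_VH_j.
\end{equation}

The space $T$ contains $T':=\bigoplus_iT_i$, where $T_i=T_{x^i}Y_j$, and $\dim T/T'\le c$. Hence there is a set $J$ of at most $c$ indices such that the map
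\begin{equation*}
T/T'\longrightarrow\bigoplus_{i\in J}\Q^n/T_i
\end{equation*}
is injective. The projection $T\to(\Q^n)^J$ then has kernel $\bigoplus_{i\notin J}T_i$. Call its image $T_J$.

Form a basis of $T$ from bases of the $T_i$ with $i\notin J$, together with lifts of a basis of $T_J$. The resulting matrix is block triangular. So the product of one Pl\"ucker coordinate of $T_J$ and one of each $T_i$, $i\notin J$, is up to sign a Pl\"ucker coordinate of $T$. Maximising at each place, and using \eqref{trivial} and \eqref{chooset}, we find
\begin{equation*}
\mathcal H(x,T)\ge\mathcal H\big((x^i)_{i\in J},T_J\big)\prod_{i\notin J}\mathcal H(x^i,T_i)\ge H_j^{-2nc+\epsilon(t-c)}\ge H_j^2.
\end{equation*}
Since $H_j\ge j$, this contradicts \eqref{upper}.
\end{proof}
In both applications, we make the height large by restricting to a residue class. The idea of counting points by combining Vojta's inequality with the pigeonhole principle appears in work of McKinnon \cite{mckinnon}.

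\section{Lattice points on spherical curves}
\label{seccurves}
\begin{prop}
\label{curves}
Let $C$ be an irreducible complex curve of degree at most $d$ on the quadric $\xi_1^2+\xi_2^2+\xi_3^2=m$. Then $\#(C\cap\E)\ll_{d,\epsilon}R^\epsilon$.
\end{prop}
The proof is given at the end of the section, and depends on the genus of $C$. We begin with elliptic curves, referring to \cite[Chapters III, IV, VII, VIII]{silverman} for their standard properties.
\begin{lemma}
\label{elliptic}
Let $E/\Q$ be an elliptic curve with globally minimal equation
\begin{equation*}
y^2+a_1xy+a_3y=x^3+a_2x^2+a_4x+a_6,\qquad|a_i|\le H.
\end{equation*}
Then $E$ has $O_\epsilon(H^\epsilon)$ rational points with $H(x,y)\le H$.
\end{lemma}
\begin{proof}
We may assume $H$ is large. Choose a prime $q\in[H^\epsilon,2H^\epsilon]$. Let $\Gamma\subset E(\Q)$ be the subgroup of points which have non-singular reduction at every prime, and which reduce to the origin modulo $q$. At a prime $p$ dividing the discriminant $\Delta_E$, the Tamagawa number is at most $\max(4,\mathrm{ord}_p\Delta_E)$. By the divisor bound, $\Gamma$ has index $O(H^{2\epsilon})$. Subtracting one of the given points in each occupied coset, we see that it suffices to count points of $\Gamma$ of height $H^{O(1)}$.

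Put $w=2y+a_1x+a_3$, and discard the origin and the $O(1)$ points with $yw=0$. We have
\begin{equation*}
w^2=4\prod_{i=1}^3(x-e_i),\qquad\Delta_E=16\prod_{i<j}(e_i-e_j)^2,
\end{equation*}
with $e_i\in\mathbb C$. Since $|\Delta_E|\ge1$, two of the $e_i$ are at least $1/2$ apart, so one of them is at least $1/4$ from $x$. Thus
\begin{equation*}
|w|\ge\rho:=\min_i|x-e_i|.
\end{equation*}
As $w$ is a non-zero rational of height $H^{O(1)}$, we also have $|\log\rho|\ll\log H$. Divide the points into $O(\log H)$ classes, according to a nearest root $e_i$ and the dyadic $r$ with $r\le\rho<2r$. Fix a class, and let $x_0$ be the abscissa of one of its points. Then $|x-x_0|\le4r$ throughout the class.

With $z=-x/y$, map the part $y\ne0$ of the affine curve to $\mathbb A^5$ by
\begin{equation*}
(x,y)\longmapsto\left(x,\ y,\ z,\ \frac zq,\ \frac{x-x_0}{4r}\right).
\end{equation*}
The closure of the image is a curve of bounded degree, smooth at our points, and these points have height $H^{O(1)}$. Let $\tau$ be the tangent vector dual to the invariant differential $dx/w$. We bound the local factors of \eqref{tanheight} from below.
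\begin{itemize}
\item If the point is $p$-integral, then $dx(\tau)$ and $dy(\tau)$ are, up to sign, the partial derivatives of the equation. One of them is a $p$-adic unit, since the reduction is non-singular. The factor is at least $1$.
\item If the point is not $p$-integral, then $|z|_p<1$. Since $dx/w\in(1+z\Z[[z]])\,dz$, we have $|dz(\tau)|_p=1$, and the factor is at least $1$. This case applies to $p=q$, where the coordinate $z/q$ gives a factor of at least $q$.
\item At the real place, the last coordinate gives at least $|w|/(4r)\ge1/4$.
\end{itemize}
The tangent line therefore has height at least $H^\epsilon/4$. By Proposition \ref{uniform} and B\'ezout's theorem, the class has $O_\epsilon(1)$ points. The total is $O(H^{2\epsilon}\log H)$, and $\epsilon$ is arbitrary.
\end{proof}

The following standard fact is proved in Section \ref{secaux}.
\begin{lemma}
\label{models}
For each $d$ there is $c$ with the following property. Let $H\ge2$, and let $C\subset\mathbb A^3$ be a geometrically irreducible curve of geometric genus at most $1$. Suppose $C$ is cut out by rational polynomials of degree at most $d$ with coefficients of height at most $H$, and has a smooth rational point of height at most $H$. Then $C$ is birational over $\Q$ to a line or to an elliptic curve in Weierstrass form. The equation, the map and its inverse can be written with degrees at most $c$ and coefficients of height at most $H^c$.
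\end{lemma}

\begin{proof}[Proof of Proposition \ref{curves} assuming Lemma \ref{models}]
The curve has at most $d^2$ singular points, which we discard, and its genus is at most $d^2$. We may assume that $d^2+1$ points of $\E$ remain. By B\'ezout's theorem, the polynomials of degree at most $d$ vanishing at these points are exactly those vanishing on $C$, and they cut out $C$. By Cramer's rule, they have a basis with integer coefficients of size $R^{O(1)}$. In particular $C$ is defined over $\Q$. There are three cases.
\begin{itemize}
\item
\underline{Genus at least $2$.}
Theorem \ref{vojta} implies that the rational points on a variety of general type over $\Q$ are not Zariski dense. By \cite[Theorem 1.1]{chm}, whose proof uses this only over the ground field, the number of rational points on a smooth projective curve over $\Q$ of genus $g\ge2$ is bounded in terms of $g$. So $C$ has $O(1)$ rational points.
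\item
\underline{Genus $1$.}
By Lemma \ref{models}, all but $O(1)$ of our points map injectively to rational points of height $R^{O(1)}$ on a Weierstrass curve with coefficients of height $R^{O(1)}$. These bounds persist on passing to the reduced minimal equation. Lemma \ref{elliptic} now applies.
\item
\underline{Genus $0$.}
By Lemma \ref{models}, $C$ is parametrised birationally by $\xi_i=G_i(s,t)/G_0(s,t)$. Here $G_0,\dots,G_3$ are binary forms of the same bounded positive degree, without common factor, with integer coefficients of size $R^{O(1)}$. Each smooth rational point comes from a pair of coprime integers $s,t$.

By elimination, there is a positive integer $N\le R^{O(1)}$ which is divisible by $\gcd_iG_i(s,t)$ for all such pairs. If the point is integral, it follows that $G_0(s,t)\mid N$. The identity
\begin{equation*}
G_1^2+G_2^2+G_3^2=mG_0^2
\end{equation*}
shows that $G_0$ has no zero in $\mathbb P^1(\R)$. So $G_0$ has a definite irreducible factor $G\in\Z[s,t]$ of degree at least $2$, and $G(s,t)=n$ for one of the $O(R^\epsilon)$ divisors $n$ of $N$.

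If $\deg G=2$, this equation has $O(R^\epsilon)$ solutions, by the divisor bound in an imaginary quadratic field. If $\deg G\ge3$, Bombieri and Schmidt \cite{bs} bound the number of coprime solutions by $O((\deg G)^{1+\omega(n)})$, where $\omega(n)$ counts the distinct prime factors of $n$. This is again $O(R^\epsilon)$.\qedhere
\end{itemize}
\end{proof}

\section{Lattice points in tubes: proof of Theorems \ref{main} and \ref{convex}}
\label{sectubes}
The set $\E$ has density at most $R^{-1+o(1)}$ on the sphere, and a tube meets the sphere in area $O(Kk)$. The following is therefore the expected bound.
\begin{prop}
\label{tubes}
For $1\le k\le K\le2R$ and all $\epsilon>0$,
\begin{equation*}
\nu(K,k)\ll R^\epsilon\left(1+\frac{Kk}R\right).
\end{equation*}
\end{prop}
\begin{proof}
Round $K$ and $k$ up to integers, and fix a tube. Choose a prime $q$ with
\begin{equation*}
M\le q\le2M,\qquad M:=R^\epsilon(1+Kk/R)^{1/2}.
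\end{equation*}
Classify the points $\mu\in\E$ of the tube by $g=\gcd(\mu_1,\mu_2,\mu_3)$ and by the residue of $\mu/g$ modulo $q$. Since $g^2\mid m$, there are $O(R^\epsilon)$ values of $g$. For each, the equation $|\mu/g|^2=m/g^2$ leaves at most $2q^2$ residues. It thus suffices to show that each class has $O(R^\epsilon)$ points.

Fix a class and a point $\mu^0$ in it. Replace the slope $u$ of the tube by a nearest point of $m^{-1}\Z^2$. This changes each coordinate of $\pi_u(\mu-\mu^0)$ by at most $2$. Define the affine embedding
\begin{equation*}
\Phi(\xi)=\left(\frac{\xi-\mu^0}{gq},\ \frac{\pi_u(\xi-\mu^0)}{4k},\ \frac{\xi_3-\mu^0_3}{2K}\right)\in\mathbb A^3\times\mathbb A^2\times\mathbb A^1,
\end{equation*}
and let $Y$ be the image of the quadric $\xi_1^2+\xi_2^2+\xi_3^2=m$. It is a smooth surface of degree $2$ over $\Q$. For $\mu$ in our class, the first three coordinates of $x=\Phi(\mu)$ are integers, the last three lie in $[-1,1]$, and $H(x)\le R^4$.

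The tangent plane $\mu^\perp$ has Pl\"ucker coordinates $(\tau_{23},\tau_{31},\tau_{12})=\mu$. So the Pl\"ucker coordinates of $T_xY$ formed from the first three coordinates are, up to sign, $\mu_i/(gq)^2$. Using these, the finite places contribute at least
\begin{equation*}
\prod_p\max_i\left|\frac{\mu_i}{g^2q^2}\right|_p=gq^2
\end{equation*}
to \eqref{tanheight}. Those formed from the last three coordinates are, up to sign,
\begin{equation*}
\frac{\mu_1}{8Kk},\qquad\frac{\mu_2}{8Kk},\qquad\frac{\mu_3-u_1\mu_1-u_2\mu_2}{16k^2}.
\end{equation*}
Since $|\mu|=R$, $|u|\ll1$ and $k\le K$, the real place contributes $\gg R/(Kk)$. Hence
\begin{equation*}
\mathcal H(x,T_xY)\gg\frac{q^2R}{Kk}\ge R^{2\epsilon}.
\end{equation*}

Apply Proposition \ref{uniform} with $H=R^4$ and exponent $\epsilon/4$. It gives a polynomial of degree $O_\epsilon(1)$ which vanishes on the class but not on the quadric. The class therefore lies on $O_\epsilon(1)$ irreducible curves of degree $O_\epsilon(1)$ on the quadric. By Proposition \ref{curves}, it has $O(R^\epsilon)$ points. The total is $O(R^{4\epsilon}(1+Kk/R))$, and $\epsilon$ is arbitrary.
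\end{proof}

\begin{proof}[Proof of Theorems \ref{main} and \ref{convex}]
In the range \eqref{range}, Proposition \ref{tubes} gives
\begin{equation*}
\min\left(1,\frac K{k^2}\right)\nu(K,k)\ll R^\eta\left(1+\frac{K^2}{kR}\right)\ll R^{4\eta}.
\end{equation*}
By Proposition \ref{reduction}, the integral of $|F|^2$ over any $A$-patch is $O(R^{5\eta}\|F\|_2^2)$, with a constant depending only on $A$ and $\eta$. Both theorems follow from Lemma \ref{patches} on taking $\eta$ small.
\end{proof}

\section{Proof of auxiliary results}
\label{secaux}
\begin{proof}[Proof of Lemma \ref{patches}]
A $C^{1,1}$ surface is locally a graph over a coordinate plane. After multiplying by a cut-off, we may take the graphing function to be compactly supported, with Lipschitz gradient. Then $\beta(Q)\ll s^2$ for squares of side $s$, which gives \eqref{adm}. The first claim follows by compactness.

Now let $B$ be a convex body of diameter at most $1$. Let $\psi$ be the supremum of the affine functions with gradient in $[-1,1]^2$ whose graphs lie below $B$. It is convex and $\sqrt2$-Lipschitz. Its graph contains every point of $\partial B$ having an outer normal $n$ with $-n_3=\max_j|n_j|$. The projection of $B$ is covered by four dyadic unit squares. Repeating this for the six signed coordinate directions, we cover $\partial B$ by $24$ graphs.

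It remains to check \eqref{adm}. Let $Q$ have side $s$ and centre $c$, and put
\begin{equation*}
v_\pm=\tfrac32s(1,\pm1),\qquad\delta_\pm(c)=\psi(c+v_\pm)+\psi(c-v_\pm)-2\psi(c)\ge0.
\end{equation*}
If $P$ is a supporting affine function at $c$, then $\psi-P$ is convex and non-negative, and its maximum on $3Q$ is attained at a corner. Hence $\beta(Q)\le\delta_+(c)+\delta_-(c)$. Along a progression with step $v_\pm$, the sum of $\delta_\pm$ telescopes and is at most $2\sqrt2|v_\pm|=6s$. For each sign, the centres of the squares $Q\subset U$ lie in at most $6/s$ such progressions. So \eqref{adm} holds with $A=72$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{models}]
Suppose there is a counterexample for each $c=1,2,\dots$. We may take the equations to be linearly independent. Their coefficients and the coordinates of the marked point then form a rational point $b_c$ of a fixed affine space. Passing to a subsequence, we may assume that the $b_c$ lie in an irreducible closed set $W$, and that every proper closed subset of $W$ contains only finitely many of them.

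Consider the corresponding family over $W$. In characteristic zero, the reduced fibres over a dense open subset of $W$ agree with the generic fibre in dimension, geometric irreducibility, geometric genus and smoothness at the marked point. So the generic fibre is a curve of genus at most $1$ over $\Q(W)$, with a smooth rational point. By Riemann--Roch, it is birational over $\Q(W)$ to a line or to an elliptic curve in Weierstrass form.

The equation and the two maps specialise over a dense open subset of $W$, and hence at $b_c$ for large $c$. Their degrees are fixed. Their coefficients are fixed rational functions of $b_c$, so they have height $H^{O(1)}$ uniformly in $c$. This is a contradiction for large $c$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{bg} E. Bombieri and W. Gubler. {\em Heights in Diophantine Geometry}. Cambridge University Press, 2006.

\bibitem{bs} E. Bombieri and W. M. Schmidt. On Thue's equation. {\em Invent. Math.} 88 (1987), 69--81.

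\bibitem{br} J. Bourgain and Z. Rudnick. Restriction of toral eigenfunctions to hypersurfaces and nodal sets. {\em Geom. Funct. Anal.} 22 (2012), 878--937.

\bibitem{twotorus} {\em Bourgain's conjecture for the two-torus via Vojta's height inequality}. Preprint, arXiv:2612.21341, 2026.

\bibitem{bgt} N. Burq, P. G\'erard and N. Tzvetkov. Restrictions of the Laplace--Beltrami eigenfunctions to submanifolds. {\em Duke Math. J.} 138 (2007), 445--486.

\bibitem{chm} L. Caporaso, J. Harris and B. Mazur. Uniformity of rational points. {\em J. Amer. Math. Soc.} 10 (1997), 1--35.

\bibitem{demeter} C. Demeter. On the Bourgain--Rudnick eigenfunction restriction conjecture in four dimensions. Preprint, arXiv:2611.29806, 2026.

\bibitem{gzz} X. Gao, C. Zhang and J. Zhang. On the Bourgain--Rudnick restriction conjecture for toral eigenfunctions. Preprint, arXiv:2612.37075, 2026.

\bibitem{hz} X. Huang and C. Zhang. Restriction of toral eigenfunctions to totally geodesic submanifolds. {\em Anal. PDE} 14 (2021), 861--880.

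\bibitem{maffucci} R. W. Maffucci. Nodal intersections for random waves against a segment on the 3-dimensional torus. {\em J. Funct. Anal.} 272 (2017), 5218--5254.

\bibitem{mckinnon} D. McKinnon. Vojta's conjecture implies the Batyrev--Manin conjecture for K3 surfaces. {\em Bull. London Math. Soc.} 43 (2011), 1111--1118.

\bibitem{openai} OpenAI. Preprint on Vojta's height inequality, 2026, as cited in \cite{twotorus}.

\bibitem{silverman} J. H. Silverman. {\em The Arithmetic of Elliptic Curves}. Second edition, Springer, 2009.

\bibitem{tataru} D. Tataru. On the regularity of boundary traces for the wave equation. {\em Ann. Scuola Norm. Sup. Pisa Cl. Sci.} 26 (1998), 185--206.

\bibitem{vojta} P. Vojta. {\em Diophantine Approximations and Value Distribution Theory}. Lecture Notes in Mathematics 1239, Springer, 1987.

\bibitem{zz} C. Zhang and Z. Zhu. Restriction estimates for toral eigenfunctions and lattice points in spherical regions. Preprint, arXiv:2606.08650, 2026.

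\end{thebibliography}

\end{document}
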